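\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\id}{id}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\eps}{\varepsilon}

\title[Stability for any number of parameters]{Bifurcations of limit cycles and elementary polycycles: stability for any number of parameters}
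\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arnold conjectured that generic finite-parameter families of vector fields on the two-sphere are structurally stable. This is false for three or more parameters: separatrix connections give rise to numerical and functional invariants.

We prove that the conjecture is true for the recurrent part of the dynamics, for any number of parameters, if the singular points are elementary. An open dense set of such families is stable and versal when phase portraits are compared near their chain recurrent sets. In particular, generic bifurcations of limit cycles from elementary polycycles of any codimension have no moduli.
\end{abstract}
\maketitle

\section{Introduction}

Structurally stable vector fields are open and dense on the sphere \cite{Pei}. V.~Arnold \cite[Sec.~I.3.2.8]{AAIS} conjectured that generic finite-parameter \emph{families} of vector fields are stable as well. This holds for one-parameter local families (see \cite{GIS,Sta} and the references there) and for some classes of two-parameter families \cite{Dor}.

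Ilyashenko, Kudryashov and Schurov \cite{IKS} disproved the conjecture. They found a numerical invariant in three-parameter unfoldings of the polycycle ``tears of the heart'', and functional invariants in six-parameter families. Goncharuk and Kudryashov \cite{GK1} showed that the same polycycle can carry any number of numerical invariants. Further invariants appear in \cite{GKS,GK2,IMS}. Some of them are visible in an arbitrarily thin neighborhood of a polycycle \cite{DI,Il}.

In all these examples the singular points are elementary, and the invariants are read off from sparkling separatrix connections, which are wandering orbits. The examples leave open whether the conjecture holds for the classical objects of bifurcation theory: singular points, limit cycles and polycycles. The general results available for an arbitrary number of parameters concern the \emph{number} of limit cycles. It is bounded in generic families with elementary singular points, by the theorems of Ilyashenko and Yakovenko \cite{IY95} and Kaloshin \cite{Kal}. A recent preprint of Gulkanov \cite{Gul}, based on \cite{OAI}, treats arbitrary singular points. Such bounds do not say whether the bifurcation diagram survives a perturbation of the family. Nor can this be settled by a finite list of cases: the ``lips'' of Kotova and Stanzo \cite{KS} give infinitely many diagrams already for three parameters.

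The goal of this paper is to prove this part of Arnold's conjecture for all families with elementary singular points. The number of parameters is arbitrary, and the result is global both on the sphere and on the base. Non-elementary singular points are not covered, see Section~\ref{sec:open}.

\section{Preliminaries}\label{sec:prelim}

Let $\Vect$ be the space of $C^\infty$ vector fields on $S^2$, and $\Vect^r$ the Banach space of $C^r$ fields. Let $B$ be a compact smooth manifold of dimension $k\ge1$, possibly with boundary. A \emph{family} $V=\{v_\alpha\}_{\alpha\in B}$ is $C^\infty$ on $B\times S^2$, and the space of families has the $C^\infty$ topology.

\begin{definition}
A singular point is \emph{elementary} if it has a non-zero eigenvalue. Denote by $\cE(B)$ the set of families all of whose singular points are elementary.
\end{definition}

The set $\cE(B)$ is open. An elementary point is hyperbolic, or \emph{semi-hyperbolic} (one zero eigenvalue), or a \emph{weak focus} (purely imaginary eigenvalues). A \emph{separatrix} is an orbit that bounds a hyperbolic sector.

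Let $\cR(v)$ be the chain recurrent set of $v$, see \cite{Con}. It is compact and invariant, and depends upper semicontinuously on $v$. It contains the non-wandering set and all polycycles, monodromic or not. On the sphere it has the following property.
\begin{itemize}
\item[(R)] $\cR(v)$ meets no closed transversal, and an orbit in $\cR(v)$ meets each transversal arc at no more than one point.
\end{itemize}
Indeed, a closed transversal bounds a trapping region, and an orbit that meets a transversal arc at two points also meets a closed transversal. By (R), the limit sets of a non-closed orbit in $\cR(v)$ consist of singular points.

\begin{definition}
Two fields are \emph{$\Omega$-equivalent}, $v\sim\tilde v$, if some orientation preserving homeomorphism of $S^2$ takes $\cR(v)$ onto $\cR(\tilde v)$ and is an orbital topological equivalence between neighborhoods of these sets. Two families are \emph{$\Omega$-equivalent} if $v_\alpha\sim\tilde v_{h(\alpha)}$ for some homeomorphism $h\colon B\to B$ and all $\alpha$. A family is \emph{$\Omega$-stable} if it is $\Omega$-equivalent to all nearby families.
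\end{definition}

This is the weak equivalence of \cite{AAIS}, applied near the chain recurrent sets. It preserves singular points, limit cycles and polycycles, their topological types, and their mutual position on the sphere.

We shall use the Leontovich--Maier classification of phase portraits \cite[\S29, Theorems 75 and 76]{ALGM}, in the graph form of \cite{Fed,GI}. Suppose that the singular points of $v$ are elementary and of finite multiplicity, and that $v$ has finitely many closed orbits. Draw a closed transversal near each attracting or repelling point, each side of a cycle, and each monodromic side of a polycycle. The \emph{graph} of $v$ consists of these transversals, the singular points, the cycles, and the separatrices cut off at the transversals. Its elements are labeled by their type and by the direction of the flow.

\begin{theorem*}[Leontovich, Maier]
If the labeled graphs of two such fields are isotopic, then the fields are orbitally topologically equivalent. The equivalence preserves orientation and respects the correspondence of singular points, cycles and separatrices.
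\end{theorem*}

Finally, \emph{definable} means definable in the o-minimal structure $\R_{\mathrm{an},\exp}$. We use dimension theory, $C^r$ cell decomposition and triangulation of definable sets \cite{vdD,DM}, with $\dim\varnothing=-1$. A property holds for a \emph{generic} point of a finite-dimensional space if it holds outside a definable set of smaller dimension.

\section{Main Theorem}

\subsection{Stability theorem}

\begin{theorem}\label{thm:main}
For every compact base $B$, the set $\cE(B)$ contains an open dense subset $\cG$ of $\Omega$-stable families. If $V\in\cG$ and $\tilde V\to V$, then the homeomorphism of $B$ that links $V$ to $\tilde V$ can be chosen to tend to the identity.
\end{theorem}

\subsection{Deformations of a generic family}

We shall derive Theorem~\ref{thm:main} from a more precise statement.

\begin{theorem}\label{thm:def}
There is an open dense set $\cG\subset\cE(B)$ such that each $V\in\cG$ has the following properties.
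\begin{enumerate}
\item[(a)] Let $V^t=\{v^t_\alpha\}$, $t\in(\R^s,0)$, be a smooth deformation of $V=V^0$. Then there is a continuous family of homeomorphisms $h_t$ of $B$ such that $h_0=\id$ and $v^t_{h_t(\alpha)}\sim v_\alpha$ for all $\alpha$ and all small $t$.
\item[(b)] Each $v_\alpha$ has finitely many singular points and closed orbits. Each point of $B$ has a compact neighborhood with a finite triangulation such that the $\Omega$-equivalence class of $v_\alpha$ is constant on every open simplex.
\end{enumerate}
\end{theorem}

\section{Proof of the Main Theorem modulo two lemmas}

\subsection{Plan of the proof}

A sparkling connection may cross a transversal any number of times. By (R), a chain recurrent orbit crosses it at most once. Hence cycles and polycycles are solutions of systems of equations of bounded length. Lemma~\ref{lem:model} writes these systems in terms of definable maps, which describe the passages near singular points, and of smooth functions that can be perturbed freely. Lemma~\ref{lem:iso} says that for generic functions the solution sets of such systems are topologically stable. The two lemmas give stability over small balls in the base, and we then glue these balls together.

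The splitting of a Poincar\'e map into normal forms and generic smooth maps comes from \cite{IY95}. To control colliding solutions we interpolate the smooth functions by polynomials. This idea is due to Grigoriev and Yakovenko \cite{GY}. Grigoriev \cite{Gri} used it to prove that generic smooth functions generate o-minimal structures, and Kergin interpolation serves a similar purpose in \cite{AL}. Our isotopy is built by successive projections, as in the equisingularity theorems of Varchenko \cite{Var} and Hardt \cite{Har}.

\subsection{A model for the recurrent dynamics}

Let $D\subset\R^k$ be the closed unit ball or half-ball, and put $K=[-1,1]\times D$. Given $l$ and $m$, let $\cF^r$ be the Banach space of pairs
\[
f=(\lambda,g),\qquad \lambda\in C^r(D,\R^l),\quad g\in C^r(K,\R^m).
\]
We regard $f$ as a function of $(\xi,\alpha)\in K$. Let $\cP_d\subset\cF^r$ be the space of polynomial pairs of degree at most $d$.

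A \emph{condition of length $n$} is a definable set $E\subset\R^l\times([-1,1]\times\R^m\times\R^m)^n$. For a vector $\lambda$ and a map $g\colon[-1,1]\to\R^m$, its solution set is
\[
E(\lambda,g)=\bigl\{(\xi_1,\dots,\xi_n) : \bigl(\lambda,(\xi_i,g(\xi_i),g'(\xi_i))_{i=1}^n\bigr)\in E\bigr\}.
\]
For $f\in\cF^r$ put $E(f;\alpha)=E(\lambda(\alpha),g(\cdot,\alpha))$. We call $E$ \emph{discrete} if for each $d\ge n(k+2)$ and generic $Q\in\cP_d$, all the sets $E(Q;\alpha)$ are finite.

We say that sets $A_t\subset\R^n$ \emph{form a covering} of the space of parameters $t$ if $\{(x,t):x\in A_t\}$ is a finite covering of that space. The number of sheets is only required to be locally constant, and may be zero.

A field in $\Vect$ is \emph{of finite type} if its singular points are elementary, its semi-hyperbolic points have finite multiplicity, and its weak foci have finite order.

\begin{lemma}\label{lem:model}
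For each field $v_0$ of finite type there is $n_0$ with the following property. For every $r>k+1$ there exist a neighborhood $\cW$ of $v_0$ in some $\Vect^{r'}$, $C^r$ maps
\[
\lambda\colon\cW\to\R^l,\qquad g\colon\cW\times[-1,1]\to\R^m,
\]
and finitely many discrete conditions $E_\nu$ of length at most $n_0$, such that the following holds. Write $g_v=g(v,\cdot)$ and $E_\nu(v)=E_\nu(\lambda(v),g_v)$.
\begin{enumerate}
\item[(a)] The derivatives of $(\lambda(v),g_v)$ at $v_0$ in the directions $w\in\Vect$ are dense in $\R^l\times C^{r-1}([-1,1],\R^m)$.
\item[(b)] Let $u_s$, $s\in[0,1]$, be a continuous path in $\cW\cap\Vect$. Suppose that for each $\nu$ the sets $E_\nu(u_s)$ form a covering of $[0,1]$. Then the fields $u_s$ have finitely many singular points and closed orbits, and are $\Omega$-equivalent to each other.
\end{enumerate}
\end{lemma}

This lemma is proved in Section~\ref{sec:model}.

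\subsection{Solution sets for generic functions}

\begin{lemma}\label{lem:iso}
For all $k$ and $n_0$ there exist $d$ and $r>k+1$ with the following property. For any $l$, $m$ and any finite list of discrete conditions $E_\nu$ of length at most $n_0$, there are an open set $\cO\subset\cF^r$ and $\eps>0$ such that the following holds.
\begin{enumerate}
\item[(a)] Let $f_\mu$ be a $C^r$ family whose parameters $\mu_i$ are indexed by the monomial basis of $\cP_d$ and range over an open set. If each $\partial f_\mu/\partial\mu_i$ is $\eps$-close in $C^{r-1}$ to its monomial, then $f_\mu\in\cO$ for almost every $\mu$.
\item[(b)] Let $f_t$, $t\in(\R^s,0)$, be a $C^r$ family with $f_0\in\cO$. Then there are a ball $T\ni0$ and a continuous family of homeomorphisms $h_t$ of $D$, $h_0=\id$, such that for all $\alpha$ and $\nu$ the sets $E_\nu(f_t;h_t(\alpha))$ form a covering of $T$.

Moreover, there are a continuous function $\varrho$ on $D$ and numbers $c_1<c_2$ such that $h_t$ preserves the sets $\{\varrho<c\}$ and $\{\varrho=c\}$ for all $c\in[c_1,c_2]$. We have $\varrho<c_1$ for $|\alpha|\le1/2$, and $\varrho>c_2$ for $|\alpha|\ge0.9$.
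\item[(c)] For each $f\in\cO$ there is a finite triangulation of $D$ such that the sets $E_\nu(f;\alpha)$ form a covering of every open simplex.
\end{enumerate}
\end{lemma}

This lemma is proved in Section~\ref{sec:iso}. Note the order of the choices. The conditions of Lemma~\ref{lem:model} depend on $r$, but $n_0$ does not, while $r$ in Lemma~\ref{lem:iso} depends only on $k$ and $n_0$.

\subsection{The generic families}

By the jet transversality theorem, families that consist of fields of finite type are dense in $\cE(B)$. Take such a family $V^*$ and a point $\alpha_0\in B$. Lemma~\ref{lem:model} for the field $v^*_{\alpha_0}$ gives $n_0$. Lemma~\ref{lem:iso} then gives $d$ and $r$. For this $r$ we get $\lambda$, $g$, $E_\nu$, and finally $\cO$ and $\eps$.

Identify a small neighborhood of $\alpha_0$ with $D$ by a rescaled chart. For $V$ close to $V^*$ put
\[
f_V(\xi,\alpha)=\bigl(\lambda(v_\alpha),g(v_\alpha,\xi)\bigr).
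\]
The map $V\mapsto f_V\in\cF^r$ is continuous. By Lemma~\ref{lem:model}(a), there are fields $w_i\in\Vect$ along which the derivatives of $(\lambda,g)$ approximate the basis monomials of $\cP_d$ that do not involve $\alpha$. Extend the families $\alpha^\gamma w_i$ from $D$ to $B$. If the neighborhood of $\alpha_0$ is small enough, then $v^*_\alpha$ is almost constant on $D$, together with its derivatives up to order $r$. Hence the derivatives of $f_V$ in the directions $\alpha^\gamma w_i$ are $\eps$-close to the basis monomials of $\cP_d$, for all $V$ near $V^*$. By Lemma~\ref{lem:iso}(a), the condition $f_V\in\cO$ is open and dense in a neighborhood of $V^*$.

Choose finitely many such charts $D_1,\dots,D_L$ so that the sets $\{|\alpha|<1/2\}$ cover $B$. The corresponding $L$ conditions define an open dense subset of a neighborhood of $V^*$. Let $\cG$ be the union of these subsets over all $V^*$. It is open and dense in $\cE(B)$.

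Theorem~\ref{thm:def}(b) follows from Lemma~\ref{lem:iso}(c) and Lemma~\ref{lem:model}(b), since open simplices are path connected.

\subsection{Two close families}

\begin{proof}[Proof of Theorem~\ref{thm:def}(a)]
Take a partition of unity $\chi_1,\dots,\chi_L$ on $B$ with $\chi_j$ supported in $\{|\alpha|<1/2\}\subset D_j$. Put
\[
V^{t,j}=V+(\chi_1+\dots+\chi_j)(V^t-V).
\]
It suffices to link $V^{t,j-1}$ to $V^{t,j}$ by a homeomorphism that is continuous in $t$ and is the identity at $t=0$. Consider the deformation
\[
W^{t,t'}=V^{t,j-1}+\chi_j(V^{t'}-V),\qquad W^{t,0}=V^{t,j-1},\quad W^{t,t}=V^{t,j}.
\]
Lemma~\ref{lem:iso}(b) gives homeomorphisms $h_{t,t'}$ of $D_j$. By Lemma~\ref{lem:model}(b), the field of $W^{t,t'}$ at the point $h_{t,t'}(\alpha)$ is $\Omega$-equivalent to $v_\alpha$.

Let $\tau\colon\R\to[0,1]$ be continuous, equal to $1$ on $(-\infty,c_1]$ and to $0$ on $[c_2,\infty)$. Put
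\[
\hat h_t(\alpha)=h_{t,\,\tau(\varrho(\alpha))t}(\alpha).
\]
This continuous map is a bijection of each of the sets $\{\varrho<c_1\}$, $\{\varrho>c_2\}$, and $\{\varrho=c\}$ with $c_1\le c\le c_2$. So it is a homeomorphism of $D_j$. It links $V$ to $V^{t,j}$ over $D_j$, because $W^{t,t'}$ does not depend on $t'$ over $\{\varrho\ge c_1\}$.

Thus $\hat h_t\circ h_{t,0}^{-1}$ links $V^{t,j-1}$ to $V^{t,j}$ over $D_j$, and is the identity on $\{\varrho\ge c_2\}$. Extend it by the identity to the rest of $B$, where the two families coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Otherwise there are $V\in\cG$, $\delta>0$ and $V_n\to V$ such that no homeomorphism $\delta$-close to the identity links $V$ to $V_n$. Take bump functions $\beta_n$ on $\R$ with disjoint supports shrinking to $0$, such that $\beta_n(1/n)=1$. After passing to a subsequence of $(V_n)$ that converges fast enough, $V^t=V+\sum\beta_n(t)(V_n-V)$ is a $C^\infty$ deformation of $V$. Since $V^{1/n}=V_n$, this contradicts Theorem~\ref{thm:def}(a).
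\end{proof}

\section{Isotopies of sets defined by generic functions}\label{sec:iso}

\subsection{General settings}

For a tuple of \emph{nodes} $z=(z_1,\dots,z_p)\in K^p$, the Kergin interpolant of $f$ is
\[
\kappa_zf(\zeta)=\sum_{i=0}^{p-1}\int_{\sigma_i}f^{(i)}(s_0z_1+\dots+s_iz_{i+1})(\zeta-z_1,\dots,\zeta-z_i)\,ds,
\]
where $\sigma_i$ is the standard simplex of volume $1/i!$. By \cite{Ker,MM}, $\kappa_z$ is a linear projector onto $\cP_{p-1}$ and is symmetric in the nodes. The polynomial $\kappa_zf$ has the same values as $f$ at the nodes, and the same first derivatives at repeated nodes. If $z'$ is a subtuple of $z$, then $\kappa_{z'}\kappa_z=\kappa_{z'}$.

The formula shows that $\kappa_zf$ is continuous in $(z,f)$ and $C^{r-p+1}$ in $z$, also where nodes collide. If $f$ is a polynomial, then $\kappa_zf$ is polynomial in $z$. Letting $z'\to z$ in the identity $\kappa_{z'}f-\kappa_zf=(\kappa_{z'}-\kappa_z)\kappa_{(z,z')}f$, we get the following.
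\begin{itemize}
\item[(K)] The $1$-jet of the map $z'\mapsto\kappa_{z'}f$ at $z$ does not change if $f$ is replaced by the polynomial $\kappa_{(z,z)}f$.
\end{itemize}
To differentiate at boundary points we extend $f$ to a neighborhood of $K$. By (K), the result does not depend on the extension.

\begin{definition}
A \emph{basic set} $S$ in $\R^a$ is given by an affine map $z\colon\R^a\to(\R^{k+1})^p$, a compact definable set $\Pi\subset z^{-1}(K^p)$, and a definable set $S_*\subset\Pi\times\cP_{p-1}$. Put
\[
J_f(w)=(w,\kappa_{z(w)}f),\qquad S(f)=J_f^{-1}(S_*).
\]
A \emph{shadow} $X$ in $\R^j$ is a finite list of basic sets $S_i$ with linear maps $\pi_i$ to $\R^j$. Put $X(f)=\bigcup\pi_iS_i(f)$. The \emph{complexity} of $X$ is the largest of the numbers $a$ and $p$ in the list. The shadow $\bar X$ is obtained by replacing all the sets $S_*$ with their closures, and $X$ is \emph{closed} if $X=\bar X$.
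\end{definition}

Unions and linear images of shadows are shadows. So are products: concatenate the tuples of nodes and use $\kappa_{z'}\kappa_z=\kappa_{z'}$. We may also intersect a shadow with a fixed definable set. Hence $X\cap\pi^{-1}Y$ is a shadow for any shadows $X$, $Y$ and any linear map $\pi$. These operations produce closed shadows from closed data. If $S$ is a basic set, then $X\setminus S$ is a shadow too. Unions do not increase the complexity, and each of the other operations at most doubles it.

Fix $d$ and put $r=2d+1$. We assume that all shadows below have complexity at most $d/2$; this is justified in Section~\ref{sec:isoproof}. Let $\dim X$ be the least $e\ge-1$ such that $\dim X(Q)\le e$ for generic $Q\in\cP_d$. Given a $C^r$ family $f_t$, where $t$ ranges over a ball $T$, we write
\[
\bX=\{(x,t):x\in X(f_t)\},
\]
and similarly for other letters. All the shadows we construct are independent of the family $f_t$. We need two properties of closures.
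\begin{itemize}
\item[(C1)] The sets $X(f)$ are uniformly bounded. If $X$ is closed, then $\bX$ is closed in $\R^j\times T$.
\item[(C2)] For generic $Q\in\cP_d$, the set $\bar X(Q)$ is the closure of $X(Q)$. Hence $\dim\bar X=\dim X$.
\end{itemize}
The first follows from the compactness of $\Pi$. For the second, note that $(w,Q)\mapsto J_Q(w)$ is a submersion $\R^a\times\cP_d\to\R^a\times\cP_{p-1}$, so taking preimages commutes with closure. Taking a generic fiber of a definable set also commutes with closure, by definable triviality \cite[Ch.~9]{vdD}.

\subsection{Negligible shadows}

A closed shadow of dimension $-1$ is called \emph{negligible}. We only care whether it is empty, so we regard it as a shadow in $\R^0$. A finite union of negligible shadows is negligible.

\begin{lemma}\label{lem:negl}
If $N$ is negligible, then the set $\cO=\{f:N(f)=\varnothing\}$ is open and has property \textup{(a)} of Lemma~\ref{lem:iso} for some $\eps>0$.
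\end{lemma}

\begin{proof}
We may assume that $N$ comes from one basic set $S$. Openness follows from the compactness of $\Pi$.

The operators $\kappa_z$, $z\in K^p$, are uniformly bounded in the $C^{r-1}$ norm and fix the monomials of degree less than $p$. So for small $\eps$ the map $(w,\mu)\mapsto J_{f_\mu}(w)$ is a submersion at all points with $w\in\Pi$. Its smoothness $r-p+1$ exceeds $a$. Split $S_*$ into $C^r$ cells. By Sard's theorem, for almost every $\mu$ the map $J_{f_\mu}$ is transverse to all the cells.

Suppose that $w\in S(f_\mu)$ for such a $\mu$. By (K), there is $Q\in\cP_d$ such that $J_Q$ meets a cell transversally at $w$. Then $S(Q')\ne\varnothing$ for all $Q'$ near $Q$, which contradicts $\dim N=-1$.
\end{proof}

\subsection{Coverings}

\begin{lemma}\label{lem:sheet}
Let $X$ be a shadow, $\pi$ a linear map to $\R^j$, and $e\ge0$. There is a closed shadow $Y'$ in $\R^j$ with $\dim Y'<e$ and the following property. If $x\in X(f_{t_0})$ and $\pi x\notin Y'(f_{t_0})$, then there is a continuous map $\sigma(u,t)\in X(f_t)$, defined near $(0,t_0)\in\R^e\times T$, such that $\sigma(0,t_0)=x$ and each map $u\mapsto\pi\sigma(u,t)$ is injective.
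\end{lemma}

\begin{proof}
It suffices to consider a basic set $S$. Split $S_*$ into $C^1$ cells. Call a point $w\in S(f)$ \emph{regular} if $J_f$ is transverse at $w$ to the cell $C$ containing $J_f(w)$, and $\pi$ has rank at least $e$ on the tangent space to $J_f^{-1}(C)$ at $w$. By (K), the non-regular points form a basic set $S'$ with the doubled tuple of nodes.

For generic $Q$ the map $J_Q$ is transverse to all the cells. On each definable manifold $J_Q^{-1}(C)$, the set where $\pi$ has rank less than $e$ has an image of dimension less than $e$. So $Y'=\pi\overline{S'}$ has dimension less than $e$ by (C2).

Near a regular point, the implicit function theorem parametrizes the manifolds $J_{f_t}^{-1}(C)$ by a $C^1$ map $\sigma(u,t)$. Restrict $u$ to an $e$-dimensional subspace on which $\pi\sigma$ has rank $e$.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $X_i$ be finitely many shadows in the spaces $\R^j\times\R^{n_i}$, each of them either closed or a basic set. Denote by $\pi$ the projections to $\R^j$, and suppose that $\pi$ has finite fibers on $X_i(Q)$ for generic $Q$. Then there are closed shadows
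\[
Y_j\supset Y_{j-1}\supset\dots\supset Y_{-1}\quad\text{in }\R^j,\qquad\dim Y_e\le e,
\]
such that $Y_j$ is a fixed cube containing all the sets $\pi X_i(f)$, and each $\bX_i$ is a finite covering over each $\bY_e\setminus\bY_{e-1}$. Here $T$ is an open ball.
\end{lemma}

\begin{proof}
For a shadow $Z$ and a linear map $\rho$, define a closed shadow
\[
\Col(Z,\rho)=\{x:(x,x)\in\overline{Z_\rho}\},\qquad Z_\rho=\{(x,x')\in Z\times Z:x\ne x',\ \rho x=\rho x'\}.
\]
By (C1), if $x\notin\Col(Z,\rho)(f_{t_0})$, then $\rho\times\id$ is injective on $\bZ$ near $(x,t_0)$. By (C2), for generic $Q$ the set $\Col(Z,\rho)(Q)$ consists exactly of the points near which $\rho$ is not injective on $Z(Q)$.

Suppose that $Y=Y_e$ is constructed and $e\ge0$. Let $X$ be one of the $X_i$, and put $Z=X\cap\pi^{-1}Y$. Then $\dim Z\le e$. The following closed shadows have dimension less than $e$.
\begin{enumerate}
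\item The shadow $Y'$ given by Lemma~\ref{lem:sheet} for $Z$, $\pi$ and $e$.
\item If $X$ is a basic set, the closure of $\pi(\bar Z\setminus X)$. Indeed, for generic $Q$ the set $\bar Z(Q)\setminus X(Q)$ lies in the frontier of $Z(Q)$.
\item The shadow $\pi\Col(Z,\pi)$. Indeed, by cell decomposition, outside a closed subset of $Y(Q)$ of dimension less than $e$, the set $Z(Q)$ is locally a finite union of disjoint continuous graphs over $Y(Q)$.
\item The intersection of the shadows $\Col(Y,\rho)$ over all coordinate projections $\rho\colon\R^j\to\R^e$. Indeed, $Y(Q)$ is an $e$-dimensional $C^1$ manifold outside a closed set of dimension less than $e$.
\end{enumerate}
Take the union of these shadows over all $i$, and let $Y_{e-1}$ be its intersection with $Y$.

Over $\bY_e\setminus\bY_{e-1}$ we have $\bX=\bZ$. The projection of this set is proper by (C1) and (2), and locally injective by (3). Let us show that it is open. Given a point $(x,t_0)$ of this set, take $\sigma$ from (1). By (4), take $\rho$ such that $\rho\times\id$ is injective on $\bY$ near $(\pi x,t_0)$. The map
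\[
(u,t)\mapsto(\rho\pi\sigma(u,t),t)
\]
is a continuous injection of an open subset of $\R^e\times T$ into $\R^e\times T$. By invariance of domain, it is open. Therefore the points $(\pi\sigma(u,t),t)$, with $(u,t)$ in any neighborhood of $(0,t_0)$, fill a neighborhood of $(\pi x,t_0)$ in $\bY$.

So the projection is a proper local homeomorphism of locally compact spaces, that is, a finite covering.
\end{proof}

\subsection{Isotopies}

\begin{lemma}\label{lem:isotopy}
Let $Z_i$ be finitely many closed shadows in $\R^j$, $j\ge1$. Let $\mathcal L$ be a non-empty open set of linear functionals on $\R^j$, and $I$ an open interval. There are $\ell\in\mathcal L$ and a negligible shadow $N$ with the following property. If $N(f_0)=\varnothing$, then for $t$ in a small closed ball $T$ there is a continuous family of homeomorphisms $h_t$ of $\R^j$ such that
\[
h_0=\id,\qquad h_t(Z_i(f_0))=Z_i(f_t),\qquad\ell\circ h_t=\theta_t\circ\ell.
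\]
Here $\theta_t$ are increasing homeomorphisms of $\R$, equal to the identity on a common subinterval of $I$.
\end{lemma}

\begin{proof}
We use induction on $j$.

\subsubsection*{Reduction to smaller dimension}
Apply Lemma~\ref{lem:sheet} to $Z_i$ with $\pi=\id$ and $e=j$, and call the resulting shadow $Z_i'$. By invariance of domain, $\bZ_i\setminus\bZ_i'$ is open. So $\bZ_i\setminus\bZ_i'$ is both open and closed in the complement of $\bZ_i\cap\bZ_i'$, and an isotopy that respects $Z_i\cap Z_i'$ also respects $Z_i$. Replacing $Z_i$ by $Z_i\cap Z_i'$, we may assume that $Z=\bigcup Z_i$ has dimension less than $j$.

\subsubsection*{The case $j=1$}
Apply Lemma~\ref{lem:cover} to $Z$ and the $Z_i$ over $\R^0$, and put $N=Y_{-1}$. For small $t$ we have $N(f_t)=\varnothing$. Then $Z(f_t)$ consists of finitely many distinct points that move continuously, and each of them belongs to the same $Z_i$ for all $t$. Choose a subinterval of $I$ that they avoid for small $t$, and define $h_t$ by piecewise linear interpolation in a coordinate $\ell\in\mathcal L$.

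\subsubsection*{Projection}
Let $j\ge2$. Call a direction \emph{good} for a set if every line in this direction meets the set in finitely many points. For a definable subset of $\R^j$ of dimension less than $j$, a generic direction is good \cite[Ch.~7, \S4]{vdD}. Counting the dimension of the set of bad pairs (polynomial, direction), we see that a generic direction is good for $Z(Q)$ for generic $Q$. Choose such a direction close to the kernel of a non-zero element of $\mathcal L$, so that some elements of $\mathcal L$ vanish on it. Take linear coordinates $(b,y)\in\R^{j-1}\times\R$ in which it is the direction of the $y$ axis.

Apply Lemma~\ref{lem:cover} to $Z$ and the $Z_i$ over $\R^{j-1}$. Then apply the induction hypothesis to the resulting shadows $Y_e$ and to the functionals in $\mathcal L$ that do not depend on $y$. We get $\ell$, a negligible shadow $N'$, and homeomorphisms $h'_t$ of $\R^{j-1}$. Put $N=N'\cup Y_{-1}$, and shrink $T$ so that $N(f_t)=\varnothing$ on $T$.

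\subsubsection*{Lifting}
Let $(b,y)\in Z(f_0)$. The map $t\mapsto(h'_t(b),t)$ sends $T$ into one set $\bY_e\setminus\bY_{e-1}$. So it has a unique lift
\[
t\mapsto\bigl(h'_t(b),\eta(b,y,t),t\bigr)\in\bZ,\qquad\eta(b,y,0)=y.
\]
For fixed $b$ and $t$, the map $y\mapsto\eta(b,y,t)$ is an increasing bijection between finite fibers of $Z$. By uniqueness of lifts, it respects each $Z_i$.

The function $\eta$ is continuous. To see this, fix $b$. The finitely many graphs of $\eta(b,y,\cdot)$ over $T$ have disjoint $\delta$-neighborhoods for small $\delta$. Since $\bZ$ is compact, for $b'$ near $b$ the graph of each $\eta(b',y',\cdot)$ lies in the union of these neighborhoods. Since $T$ is connected, it lies in one of them, which is determined by the value $y'$ at $t=0$.

\subsubsection*{Extension}
Take a cube $[-L,L]^j$ whose interior contains all the sets $Z(f)$. Order the compact space $[-L,L]^j\times T$ by comparing the coordinates $y$ of points with the same $(b,t)$. Extend $\eta$ by the formula $\eta=y$ to the boundary of the cube and to $\{t=0\}$. We get a continuous strictly increasing function on a closed subset.

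Nachbin's theorem \cite[Ch.~I, \S3]{Nac} states that, in a compact Hausdorff space with a closed partial order, a continuous non-decreasing function from a closed subset to a segment extends to such a function on the whole space. Given two points $(b,y_1,t)<(b,y_2,t)$, we may first extend $\eta$ to them so that it stays strictly increasing, and then apply this theorem. The extension satisfies a strict inequality at this pair and at all nearby pairs. Countably many extensions $\eta_1,\eta_2,\dots$ with values in $[-L,L]$ serve all pairs. So $\hat\eta=\sum2^{-n}\eta_n$ is a continuous extension of $\eta$ that is strictly increasing in $y$.

Put $\hat\eta=y$ outside the cube. The maps $h_t(b,y)=(h'_t(b),\hat\eta(b,y,t))$ have all the required properties.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:iso}}\label{sec:isoproof}

Embed $D$ into $\R^{k+1}$ by $\iota(\alpha)=(|\alpha|^2,\alpha)$. The sets
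\[
X_\nu(f)=\{(\iota(\alpha),\xi):\alpha\in D,\ \xi\in E_\nu(f;\alpha)\}
\]
are basic, with the nodes $(\xi_i,\alpha)$ taken twice each. The conditions are discrete, so for $d\ge n_0(k+2)$ we may apply Lemma~\ref{lem:cover}. It gives shadows $Y_e$ in $\R^{k+1}$. Apply Lemma~\ref{lem:isotopy} to these shadows and to the constant shadow $\iota(D)$, with
\[
\mathcal L=\bigl\{\ell:\bigl|\ell(\iota(\alpha))-|\alpha|^2\bigr|<0.1\text{ on }D\bigr\},\qquad I=(0.4,0.6).
\]
Let $\cO$ be the set of $f$ for which both $N(f)$ and $Y_{-1}(f)$ are empty.

Apart from unions, each shadow in this construction is obtained from the initial ones by operations whose nesting depth is bounded in terms of $k$. Each operation, including the passage from $S$ to $S'$ in Lemma~\ref{lem:sheet}, at most doubles the complexity. So all complexities are bounded by a number $c(k,n_0)$. It does not depend on $d$, $l$, $m$, or on the number and the shape of the conditions. We therefore take $d=\max(2c(k,n_0),n_0(k+2))$.

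Now (a) is Lemma~\ref{lem:negl}. For (b), restrict $h_t$ to $\iota(D)$ and put $\varrho=\ell\circ\iota$. Each map $t\mapsto(h_t(\iota(\alpha)),t)$ takes values in one set $\bY_e\setminus\bY_{e-1}$, over which all $\bX_\nu$ are coverings.

For (c), join $f$ by a segment in $\cO$ to a polynomial $f_1$ of some high degree. A composition of finitely many isotopies along this segment preserves $\iota(D)$ and takes each $Y_e(f)$ to $Y_e(f_1)$. The sets $Y_e(f_1)$ are definable, so $\iota(D)$ has a finite triangulation compatible with them. Pull this triangulation back. \qed

\section{Construction of the model}\label{sec:model}

In this section we prove Lemma~\ref{lem:model}. Put $\cR_0=\cR(v_0)$. The hyperbolic nodes and foci of $v_0$ and its weak foci are attracting or repelling, so they are isolated in $\cR_0$. We start with the other singular points.

\subsection{Normal forms}

The next lemma is a version of the finitely smooth normal forms of \cite{IY91}. We need the vector field itself as the parameter, so we include the proof. The flat terms are removed by Nelson's method \cite{Nel}.

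\begin{lemma}\label{lem:nf}
Let $p$ be a hyperbolic saddle of $v_0$, or a semi-hyperbolic point of multiplicity $\mu$. For every $r$ there is $r'$ such that each $v$ close to $v_0$ in $\Vect^{r'}$ is, in a chart near $p$ and up to a non-vanishing factor, equal to
\begin{align}
&xA_1(u)\partial_x-yA_2(u)\partial_y,&&u=x^iy^j,\quad A_1(0),A_2(0)>0,\label{eq:saddle}\\
\text{or}\quad&P(x)\partial_x+yA(x)\partial_y,&&\deg A<\deg P=\mu,\quad A(0)\ne0,\label{eq:sn}
\end{align}
respectively. Here $A_1$, $A_2$ are polynomials of bounded degree, constant if $p$ is non-resonant. The polynomial $P$ is monic, and $P=x^\mu$ for $v=v_0$.

The chart is $C^r$ jointly in $v$ and the point. The vector $\lambda_p(v)$ of the free coefficients is $C^r$ in $v$ and is a submersion at $v_0$. Both depend only on the restriction of $v$ to a prescribed neighborhood of $p$.
\end{lemma}

\begin{proof}
The map $(v,\zeta)\mapsto v(\zeta)$ is $C^{r'}$ on $\Vect^{r'}\times S^2$. So we deal with a finitely smooth family with a Banach parameter, and the usual theorems on the dependence of flows and invariant manifolds on parameters apply. Each step below loses finitely many derivatives, and $r'$ is taken large enough to cover the loss.

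\subsubsection*{Saddle}
Fix a large $n$. Take smooth coordinates in which the axes are invariant for $v_0$ and the $(2n+1)$-jet of $v_0$ is in the resonant normal form. Straighten the separatrices of $v$, so that $v=xa_1\partial_x-ya_2\partial_y$. Polynomial changes that preserve the axes remove from $a_1$, $a_2$ all monomials of degree at most $2n$ that are non-resonant for $v_0$. Then
\[
(a_1,a_2)=(A_1(u),A_2(u))+x^nR_1+y^nR_2.
\]
If $v-v_0$ consists of resonant monomials, then all these changes are trivial. Hence $\lambda_p$ is a submersion.

Cut off the non-constant parts of $a_1$, $a_2$ outside a small disc. We get a field $X_2$ on the plane. Let $X_1$ be the same field without the term $y^nR_2$, and $X_0$ the field without both remainders. Denote their flows by $\phi_i^t$. For all three fields, $a_1,a_2\ge c>0$ and the first derivatives in $(x,y)$ are bounded by $L$, where $c$ and $L$ depend only on the eigenvalues. We have
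\[
\frac d{dt}\bigl(\phi_1^{-t}\circ\phi_2^t\bigr)=\bigl(D\phi_1^{-t}\cdot(X_2-X_1)\bigr)\circ\phi_2^t .
\]
By the variational equations, the derivatives of the flows up to order $r+1$ in $(v,x,y)$ grow at most exponentially, at a rate determined by $r$ and $L$. The field $X_2-X_1$ is divisible by $y^n$, and $|y|$ decays along $\phi_2^t$ at least as fast as $e^{-ct}$. So on a bounded domain the right hand side has $C^r$ norm $O(e^{(C-c(n-r))t})$, where $C=C(r,L)$.

For large $n$ the maps $\phi_1^{-t}\circ\phi_2^t$ thus converge in $C^r$ as $t\to+\infty$. The limit is tangent to the identity at the origin and conjugates $X_2$ to $X_1$. The same argument with $t\to-\infty$ conjugates $X_1$ to $X_0$.

\subsubsection*{Semi-hyperbolic point}
We may assume that $r>2\mu$. Take $C^{r'+1}$ coordinates in which $\{y=0\}$ is a center manifold of $v_0$. Use a fixed cutoff to select a center manifold of $v$, and straighten it. After division by a non-vanishing factor, $v$ becomes $\dot x=G(x,y)$, $\dot y=-y$.

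Cut $G$ off in $x$ and shrink the ranges of $y$ and $v$, so that $|G_x|\le L$ with $L$ as small as we wish. Compare the scalar equations $\dot x=G(x,ye^{-t})$ and $\dot x=G_0(x)$, where $G_0=G(\cdot,0)$ and $y$, $v$ are parameters. Their right hand sides differ by $O(e^{-t})$ together with the derivatives, while the derivatives of the solutions are $O(e^{CLt})$, with $C$ depending only on the order. So the limit used above exists, with any prescribed finite smoothness. It gives a new coordinate $x$, equal to the old one on $\{y=0\}$, in which $\dot x=G_0(x)$.

Division with remainder by the general monic polynomial $P$ of degree $\mu$ can be done by linear operators that are smooth in the coefficients of $P$ and lose finitely many derivatives \cite[Sec.~7.5]{Hor}. For $v=v_0$ and $P=x^\mu$, the remainder of $G_0$ vanishes and has an invertible derivative in the coefficients of $P$. By the implicit function theorem, $G_0=qP$ with $q\ne0$, where $q$ and $P$ depend smoothly on $v$. Divide once more: $-1/q=A+bP$. Replacing $y$ by $y\exp(-\int_0^xb)$ turns the field into $q$ times \eqref{eq:sn}.

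Finally, differentiate the identity $G_0\cdot(A+bP)=-P$ with respect to $v$ at $v_0$. There $G_0P$ is divisible by $x^{2\mu}$. So the variation of $G_0$ modulo $x^{2\mu}$ is a linear function of the variations of $P$ and $A$. Perturbations of the $x$-component of $v_0$ keep the center manifold and produce any variation of $G_0$ modulo $x^{2\mu}$. Hence $\lambda_p$ has the maximal rank $2\mu$.
\end{proof}

The orbits of these normal forms are definable, uniformly in the coefficients. For \eqref{eq:sn} they lie on vertical lines, on the axis $y=0$, or on the curves $d\ln|y|=A\,dx/P$. For \eqref{eq:saddle}, either $u$ is constant along the orbit, and then the field is linear on it, or
\[
d\ln|x|=\frac{A_1\,du}{u(iA_1-jA_2)},\qquad d\ln|y|=\frac{-A_2\,du}{u(iA_1-jA_2)}.
\]
By partial fractions, the integral of a rational function of bounded degree is definable in its coefficients and the endpoints. The local separatrices lie on the \emph{invariant lines} $\{xy=0\}$ for \eqref{eq:saddle} and $\{yP(x)=0\}$ for \eqref{eq:sn}.

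\subsection{A cross-section}

The set $\cR_0$ may have interior points, as it does for the ``lips''. Still, it has a cross-section that none of its orbits grazes.

\begin{lemma}\label{lem:section}
There is a finite disjoint union $\Gamma$ of smooth compact arcs transverse to $v_0$, with endpoints outside $\cR_0$, that meets every non-singular orbit in $\cR_0$.
\end{lemma}

\begin{proof}
Near a saddle or a semi-hyperbolic point, take a normalizing $C^3$ chart. The function $x^2-y^2$, respectively $\int_0^xP+A(0)y^2/2$, has non-zero derivative along $v_0$ at all nearby non-singular points. In particular, no non-singular orbit of $\cR_0$ stays near a singular point for all time.

Use a partition of unity to build a $C^1$ field $w$ that is transverse to $v_0$ at all non-singular points and is tangent to the level curves of these functions near their singular points. Only finitely many orbits of $w$ tend to those points, since they must lie on the zero level.

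Let $\zeta\in\cR_0$ be a non-singular point outside these orbits. We claim that both semi-orbits of $w$ through $\zeta$ leave $\cR_0$. A semi-orbit that stays in $\cR_0$ cannot tend to a singular point, because the remaining singular points are isolated in $\cR_0$. So it has a non-singular limit point in $\cR_0$, and crosses the $v_0$-orbit of that point repeatedly. This contradicts (R), whether the semi-orbit is closed or not. Thus $\zeta$ is an interior point of an arc of a $w$-orbit with endpoints outside $\cR_0$.

By (R), every non-singular orbit in $\cR_0$ contains such a point $\zeta$. It also meets the compact set obtained from $\cR_0$ by deleting small neighborhoods of the singular points. So finitely many of our arcs meet all these orbits. The arcs lie on non-closed orbits of $w$, so overlapping arcs can be merged. A $C^1$-small perturbation makes them $C^\infty$ and, by compactness, preserves their properties.
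\end{proof}

Fix $\Gamma$, and let $n_0\ge2$ be at least the number of its arcs. By (R), for $v$ near $v_0$ each orbit in $\cR(v)$ meets $\Gamma$ at no more than $n_0$ points. Only now do we fix $r$.

\subsection{Charts on the cross-section}

Regard $\Gamma$ as a subset of $\R$. Put $F=\Gamma\cap\cR_0$. Let $\Delta_v$ be the partially defined first return map to $\Gamma$, and write $\Delta=\Delta_{v_0}$.

Apply Lemma~\ref{lem:nf} to all saddles and semi-hyperbolic points $p$, in neighborhoods disjoint from $\Gamma$ and from each other. Let $\lambda(v)$ be the list of all $\lambda_p(v)$. Let $U_p$ be a small round closed disc in the normalizing chart. Denote by $I_p^+$ (by $I_p^-$) the compact set of points of $\partial U_p$ whose positive (negative) $v_0$-semi-orbits stay in $U_p$. Along such a semi-orbit neither $|x|$ nor $|y|$ increases, and one of them has non-zero derivative. So $v_0$ is transverse to $\partial U_p$ on $I_p^\pm$. We shall use the following fact and its time reversal.
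\begin{itemize}
\item[(P)] Let $v_i\to v_0$, and let points of $\partial U_p\cap\cR(v_i)$ tend to $I_p^+$. If their positive semi-orbits return to $\partial U_p$, then the first return points accumulate only on $I_p^-\cap\cR_0$.
\end{itemize}
Indeed, the time spent in $U_p$ tends to infinity, and $\cR$ is upper semicontinuous.

Let $\cD_\lambda$ be the passage map through the discs. It sends a point of transverse entry to the first return of its orbit to the circle, if this return exists and is transverse. It is a definable analytic local diffeomorphism whose domain is open jointly in $\lambda$ and the point.

Let $F_p^+$ (respectively $F_p^-$) be the set of points of $F$ whose positive (negative) semi-orbits tend to $p$ without meeting $\Gamma$ again. Put $F^\pm=\bigcup F_p^\pm$. Then $\Delta$ is a bijection $F\setminus F^+\to F\setminus F^-$. It is smooth near each point of $F\setminus F^+$, because $\partial\Gamma$ does not meet $\cR_0$. For the same reason, the flow gives homeomorphisms $I_p^\pm\cap\cR_0\to F_p^\pm$. So the sets $F^\pm$ are compact. On small neighborhoods $O^\pm$ of $F^\pm$, each a finite union of closed intervals, the flow of $v$ defines embeddings
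\[
\varphi_v^0\colon O^+\to\bigcup\partial U_p,\qquad\psi_v^0\colon O^-\to\bigcup\partial U_p .
\]
We shall choose definable analytic coordinates near their images, and regard $\varphi^0_v$, $\psi^0_v$ and $\cD_\lambda$ as real functions.

\begin{lemma}\label{lem:charts}
On a neighborhood of $F$ in $\Gamma$ there are charts $\varphi_v$ and $\psi_v$, of class $C^r$ in $(v,x)$, and there is a definable $C^r$ family $M_\lambda$ of local diffeomorphisms with an open domain, such that for $v$ near $v_0$:
\begin{enumerate}
\item[(a)] $\varphi_v=\varphi_v^0$ near $F^+$, and $\psi_v=\psi_v^0$ near $F^-$;
\item[(b)] $\psi_v(x')=M_{\lambda(v)}(\varphi_v(x))$ implies $x'=\Delta_v(x)$, and the converse holds for $x\in\cR(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (P), we may shrink $O^+$ so that $\Delta$ maps $(F\cap O^+)\setminus F^+$ into the interior of $O^-$, and
\begin{equation}\label{eq:passage}
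\psi_v^0\circ\Delta_v=\cD_{\lambda(v)}\circ\varphi_v^0
\end{equation}
near each point of this set. Take a compact neighborhood $O'$ of $F^+$ and a semialgebraic $C^r$ function $\chi$ that equals $1$ near $O'$ and is supported in the interior of $O^+$. The map $\Delta$ is smooth near the compact set $F'=F\setminus\operatorname{int}O'$.

By polynomial approximation, choose the coordinates on the circles so that $\varphi^0_{v_0}$ and $\psi^0_{v_0}$ are $C^1$-close to the identity. Using a fixed cutoff, extend $\varphi_v^0$ from a neighborhood of the support of $\chi$ to a chart $\varphi_v$ on $\Gamma$ close to the identity. Take a polynomial $M^0$ that is $C^1$-close to $\Delta$ near $F'$, and put
\[
M_\lambda=\chi\cD_\lambda+(1-\chi)M^0 .
\]
For $\lambda$ near $\lambda(v_0)$, this map is $C^1$-close to $\Delta$ near $F'$. Define
\[
\psi_v=\begin{cases}
M_{\lambda(v)}\circ\varphi_v\circ\Delta_v^{-1}&\text{near }\Delta(F'),\\
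\psi_v^0&\text{near }F\setminus\Delta(F\setminus O').
\end{cases}
\]
These two compact sets cover $F$. Near their intersection $\Delta(F\cap\partial O')$ the two formulas agree by \eqref{eq:passage}. So $\psi_v$ is defined on a neighborhood of $F$. This neighborhood can be fixed before the approximations are chosen. Then $\psi_v$ is $C^1$-close to the identity on it, and hence is a chart.

By (P), the set
\[
\Lambda=\{(x,\Delta(x)):x\in F\setminus F^+\}\cup\bigcup_pF_p^+\times F_p^-
\]
is compact, and as $v\to v_0$ the pairs $(x,\Delta_v(x))$ with $x\in\Gamma\cap\cR(v)$ accumulate only on $\Lambda$. Near each point of the first part of $\Lambda$, the two equalities in (b) are equivalent by construction. Near $F_p^+\times F_p^-$ we have $M_\lambda=\cD_\lambda$. There the first equality describes an orbit arc from $x$ through $U_p$ to $x'$, so it implies the second. The converse for $x\in\cR(v)$ follows from (P).

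It remains to restrict $\lambda$ to a small open ball, and the graph of $M_\lambda$ to a small open semialgebraic neighborhood of $(\varphi_{v_0}\times\psi_{v_0})(\Lambda)$.
\end{proof}

\subsection{The free functions: proof of Lemma~\ref{lem:model}(a)}

Put $g_v=\varphi_v\circ\psi_v^{-1}$ on a small neighborhood $\Xi$ of $\psi_{v_0}(F)$ that is a finite union of closed intervals. In the chart $\psi_v$, the Poincar\'e map on $\cR(v)$ is
\[
\xi\mapsto M_{\lambda(v)}(g_v(\xi)).
\]

For each weak focus we add one more interval to $\Xi$, in a separate copy of $\R$. Take coordinates $(x,y)$ centered at the focus in which the linear part of $v_0$ generates rotations. Let $g_v$ be the half-turn map of the horizontal line through the singular point of $v$, written in the coordinate $x$ on a small interval around $0$. Polar coordinates show that it is $C^r$ in $(v,x)$. Put $M_\lambda=\id$ there. Closed orbits near the focus correspond to orbits of $g_v$ of period two.

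Rescale each of the $m$ intervals of $\Xi$ to $[-1,1]$. Then $g_v$ becomes a map $[-1,1]\to\R^m$. To prove (a), we use three kinds of perturbations.

First, perturb $v_0$ in a thin flow box just before $\Gamma$. This replaces $\Delta$ by $\theta\circ\Delta$ and $\psi$ by $\psi\circ\theta^{-1}$, and does not change $\varphi$ or $\lambda$. So $g$ becomes $\varphi\circ\theta\circ\psi^{-1}$. The first variation of $\theta$ near $F$ is an arbitrary smooth function. We obtain a dense set of variations of these components of $g$.

Second, by Lemma~\ref{lem:nf} and the density of $\Vect$ in $\Vect^{r'}$, smooth perturbations give every variation of $\lambda$.

Third, consider perturbations near a weak focus. They affect only its own component of $g$. Adding $(x^2+y^2)^i(x\partial_x+y\partial_y)$ gives a variation $cx^{2i+1}+\dotsb$ with $c\ne0$. Conjugating $v_0$ by the flow of $x^{2i}\partial_x$ gives the variation $g^{2i}-x^{2i}g'=2x^{2i}+\dotsb$. So any finite jet at $0$ can be obtained. Perturbations in flow boxes just before the horizontal line give all smooth variations that vanish near $0$. Together these variations are dense in $C^{r-1}$, which proves (a).

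\subsection{The conditions}

We take three groups of conditions. For those in the last two groups, we also specify the interval of $\Xi$ that contains each $\xi_i$.

\emph{Singular points.} For each semi-hyperbolic point of $v_0$ and each $j\le\mu$: the number $\xi_1\in[-1,1]$ is a root of $P$ of multiplicity $j$.

\emph{Connections.} For $n\le n_0$: we have $\xi_{i+1}=M_\lambda(g(\xi_i))$ for $i<n$, and $\xi_1$, $g(\xi_n)$ are the coordinates of an exit point and an entry point on the circles $\partial U_p$ that lie on invariant lines.

\emph{Closed orbits.} For $n\le n_0$: the points $\xi_1,\dots,\xi_n$ are distinct, $g'(\xi_i)\ne0$, and $\xi_{i+1}=M_\lambda(g(\xi_i))$ for all $i$ modulo $n$. For the interval of a weak focus we take only $n=2$.

The first two groups always have finitely many solutions. Let us show that the third group is discrete. A solution is determined by $\xi_1$. So if $E(Q;\alpha)$ is infinite, then by o-minimality $(M_\lambda\circ g)^n$ is the identity on an interval. In particular, at some solution its $(k+1)$-jet is that of the identity.

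Fix $\alpha$ and $\xi$. For $d\ge n(k+2)$, the vector $\lambda(\alpha)$ and the $(k+1)$-jets of $g(\cdot,\alpha)$ at the points $\xi_i$ are independent linear functions of $Q\in\cP_d$. Given $\lambda(\alpha)$, our requirements leave finitely many possibilities for the $n$ values $g(\xi_i)$. They also determine $k+1$ derivatives of $g$ at $\xi_1$ in terms of the remaining data. So they have codimension at least $n+k+1$ in $\cP_d$. Since $(\alpha,\xi)$ has only $n+k$ coordinates, they are nowhere satisfied for generic $Q$.

\subsection{Persistence of phase portraits: proof of Lemma~\ref{lem:model}(b)}

We take $\cW$ small. Then for $v\in\cW$, each orbit in $\cR(v)$ either meets $\Gamma$ or lies in the chosen neighborhood of a singular point of $v_0$. This follows from Lemma~\ref{lem:section} and upper semicontinuity.

Let $u_s$ be a path as in the lemma, and fix $s_0$. It suffices to prove that $u_s\sim u_{s_0}$ for $s$ near $s_0$.

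\subsubsection*{Singular points}
The real roots of each $P$ move continuously and keep their multiplicities. The other singular points are non-degenerate. So the singular points of $u_s$ move continuously without merging or splitting. By the normal forms, the same is true of their sectors and local separatrices.

\subsubsection*{Closed orbits}
No closed orbit lies in a disc $U_p$, or near a hyperbolic node or focus. By Lemma~\ref{lem:charts}(b), closed orbits therefore correspond bijectively to solutions of the third group, up to cyclic permutation. So there are finitely many of them, and they also move continuously without merging or splitting.

\subsubsection*{Chain recurrent separatrices}
Let $\gamma\subset\cR(u_{s_0})$ be a separatrix. By (R), it tends to singular points at both ends. If at one end it enters the interior of a parabolic sector, then it does so for all nearby $s$, because this sector persists.

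Suppose that $\gamma$ is a separatrix at both ends. If it lies in a disc $U_p$, then it is a segment of the axis between consecutive roots of $P$, and it persists. Otherwise it meets $\Gamma$ at consecutive points $x_1,\dots,x_n$, where $n\le n_0$. The point $x_n$ is close to $F$ and has no image under the Poincar\'e map, so it is close to $F^+$. By (P), its orbit never leaves the disc after the entry point $\varphi^0(x_n)$, since otherwise it would return to $\Gamma$. Hence this entry point lies on an invariant line. The same holds for the exit point $\psi^0(x_1)$.

So $\gamma$ gives a solution of the second group, which continues to nearby $s$. The points where the invariant lines meet the circles stay distinct and move continuously. Therefore the continued solution is a connection between the same two local separatrices. In all cases the closure of $\gamma$ depends continuously on $s$.

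\subsubsection*{Cutting the sphere}
By the Poincar\'e--Bendixson theorem, each chain component of $u_{s_0}$ contains a singular point or a closed orbit. So there are finitely many components. Regular level curves of a smooth Lyapunov function \cite{Con,Wil} are disjoint closed transversals that cut $S^2$ into blocks, each containing at most one component. These curves remain transversals for $s$ near $s_0$.

Fix a block $\Sigma$. Let $\hat u_s$ equal $u_s$ on $\Sigma$, and in each complementary disc let it have a single hyperbolic node that attracts or repels the whole disc. Use the curves of $\partial\Sigma$ as the transversals around these nodes in the graph of $\hat u_s$.

A separatrix of $\hat u_{s_0}$ either crosses $\partial\Sigma$ or stays in $\Sigma$. In the first case it still crosses $\partial\Sigma$ for nearby $s$. In the second case both its limit sets lie in one chain component. Then it is chain recurrent, and persists by the previous step. This accounts for all separatrices of $\hat u_s$, and there are no new singular points or cycles. Hence the labeled graph of $\hat u_s$ changes by an isotopy for $s$ near $s_0$.

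The Leontovich--Maier theorem gives an orientation preserving equivalence between $\hat u_{s_0}$ and $\hat u_s$ that matches the added nodes. Each curve of $\partial\Sigma$ and its image both cross every non-singular orbit of the basin of the corresponding node exactly once. After sliding along the orbits, we may therefore assume that the equivalence preserves these curves.

Change the equivalence in a thin collar of $\partial\Sigma$ so that it becomes the identity on $\partial\Sigma$, and glue the resulting maps over all blocks. Pseudo-orbits with small jumps cannot cross a closed transversal backwards, so $\cR(u_s)\cap\Sigma=\cR(\hat u_s)\cap\Sigma$. Thus the glued homeomorphism takes $\cR(u_{s_0})$ onto $\cR(u_s)$, and is an orbital equivalence outside the collars. This proves Lemma~\ref{lem:model}, and with it Theorems~\ref{thm:main} and~\ref{thm:def}. \qed

\section{Corollaries and conjectures}

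\subsection{Versality}

\begin{corollary}\label{cor:versal}
A family $V\in\cG$ is versal up to $\Omega$-equivalence at every point $\alpha_0$. That is, for each smooth finite-parameter unfolding $\{w_t\}$ of $v_{\alpha_0}$ there is a continuous germ $\alpha(t)$ such that $\alpha(0)=\alpha_0$ and $w_t\sim v_{\alpha(t)}$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:def}(a) to $v_\alpha^t=v_\alpha+w_t-w_0$, and put $\alpha(t)=h_t^{-1}(\alpha_0)$.
\end{proof}

So additional parameters produce no new configurations of limit cycles and polycycles.

\subsection{Absence of moduli}

\begin{corollary}
The set $\cG$ splits into at most countably many $\Omega$-equivalence classes, and each of them is open. The fields of a family in $\cG$ belong to finitely many $\Omega$-equivalence classes, and the list of these classes is the same for all nearby families.
\end{corollary}

\begin{proof}
The classes are open by Theorem~\ref{thm:main}, and the space of families is separable. The second statement follows from Theorem~\ref{thm:def}(b), the compactness of $B$, and Theorem~\ref{thm:main}.
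\end{proof}

These results apply to the unfoldings of ``tears of the heart''. A generic one is $\Omega$-stable, although it is structurally unstable by \cite{IKS}. None of the invariants of \cite{IKS,GK1} can be recovered from the $\Omega$-equivalence class of the unfolding. Goncharuk and Kudryashov \cite[Conjecture~1]{GK1} expect four parameters to give a versal unfolding of this polycycle. By Corollary~\ref{cor:versal}, three parameters generically suffice for the recurrent dynamics.

The proof also shows where the invariants come from. Corresponding fields of two close generic families are joined by a finite chain of fields, in which neighbors become orbitally equivalent after the sphere is cut along closed transversals. Only the gluing along these transversals fails to be stable.

\subsection{Non-elementary points and finite lists}\label{sec:open}

In a generic family, non-elementary singular points occur over a set of codimension at least two in the base. Theorem~\ref{thm:main} applies over any compact smooth domain that avoids this set. Near the set itself we have no substitute for Lemma~\ref{lem:nf}, and the following statement is not proved here.

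\begin{conjecture}
$\Omega$-stable families are dense among all smooth families of vector fields on $S^2$ with a compact base.
\end{conjecture}

The example of \cite{KS}, which rules out a finite classification, uses saddle-nodes.

\begin{problem}
Fix $k$, and consider generic local $k$-parameter families with only hyperbolic singular points. Are there finitely many partitions of the base into $\Omega$-equivalence classes, up to homeomorphism?
\end{problem}

\end{document}
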